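\documentclass[reqno,centertags]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\wti}{\widetilde}
\newcommand{\veps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\can}{\mathrm{can}}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}

\begin{document}
\title[Meromorphic Symbols and Toeplitz Eigenvalues]{Meromorphic Symbols and the
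Eigenvalue Distribution of Nonselfadjoint Toeplitz Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute $\limsup\abs{\det(T_n(a)-\lambda)}^{1/n}$, for a.e.\ $\lambda$, for every
complex symbol $a$ in $H^s$, $s>\frac14$, and for every piecewise continuous symbol
whose essential range has zero area. The answer is an infimum over the circles to
which $a$ continues meromorphically. This identifies the limiting eigenvalue
distribution of $T_n(a)$ whenever it exists. In particular, as Widom conjectured,
such a limit is the distribution of the values of $a$ unless $a$ continues
analytically to an annulus on one side of the unit circle. There is no condition on
winding numbers, and in the Sobolev case the symbol may be unbounded or space
filling. The proofs rest on Szeg\H{o} recursion and a maximum principle for the
Desnanot--Jacobi identity.
\end{abstract}

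\maketitle

\section{Introduction}\label{s1}

We study how the analytic continuation of a function on the unit circle,
$\partial\bbD$, governs the size of its Toeplitz determinants. For complex-valued
$f\in L^2(\partial\bbD,\frac{d\theta}{2\pi})$ with Fourier coefficients $f_j$, let
\begin{equation}\label{1.1}
T_n(f)=(f_{i-j})_{0\le i,j<n},\quad D_n(f)=\det T_n(f),\quad
G(f)=\exp\int\log\abs{f}\,\frac{d\theta}{2\pi}
\end{equation}
with $D_0=1$. Given a symbol $a$, let $\nu_n$ be the normalized counting measure of
the eigenvalues of $T_n(a)$. Let $\nu_\can$, the \emph{canonical distribution}, be
the image of $\frac{d\theta}{2\pi}$ under $a$. If
$U^\nu(\lambda)=\int\log\abs{w-\lambda}\,d\nu(w)$, then
\begin{equation}\label{1.2}
U^{\nu_n}(\lambda)=\frac1n\log\abs{D_n(a-\lambda)},\qquad
U^{\nu_\can}(\lambda)=\log G(a-\lambda)
\end{equation}
So to find $\lim\nu_n$, one needs the exponential rate of Toeplitz determinants
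whose symbols wind around the origin or pass through it. The earlier work most
relevant to us is the following.

\begin{itemize}
\item[A.] Szeg\H{o} showed that $\nu_n\to\nu_\can$ for bounded real $a$ (see
\cite{BS}). Tilli \cite{Til} extended this to bounded $a$ whose essential range has
empty interior and connected complement.

\item[B.] Schmidt--Spitzer \cite{SS} and Hirschman \cite{Hir} found the limit for
Laurent polynomials, and Day \cite{Day} for rational symbols. It is usually not
canonical; for $a(z)=z$ it is a point mass.

\item[C.] Widom \cite{W90,W94} conjectured that the distribution is canonical unless
$a$ extends analytically to an annulus $r<\abs z<1$ or $1<\abs z<R$. He confirmed
this for certain piecewise smooth symbols and obtained results along subsequences in
cases with winding number $\pm1$. For Fisher--Hartwig symbols, see
Basor--Morrison \cite{BM} and Libby \cite{Lib}; for a survey of Widom's work, see
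\cite{BBE}. Bucht--Christiansen \cite{BC} list the determination of the limit for
general complex symbols as open.

\item[D.] For a positive weight $w$, the Verblunsky coefficients are
$\alpha_{n-1}=\pm D_n(z^{-1}w)/D_n(w)$. Nevai--Totik \cite{NT} proved that their
exponential rate gives the radius of analyticity of $D(z)^{-1}$, where $D(z)$ is
the Szeg\H{o} function. Simon \cite{Sim} proved that $D(z)^{-1}$ is meromorphic in
the plane exactly when $\alpha_n$ has a complete expansion in exponentials, and
located its poles up to products $z_1\bar z_2z_3\cdots z_{2\ell-1}$. These are
theorems about symbols of winding number $-1$.

\item[E.] For smooth symbols of winding number $k$, there are asymptotic formulae
for $D_n$ in terms of a $\abs k\times\abs k$ determinant of Fourier coefficients;
see B\"ottcher--Widom \cite{BW}. In general they give no lower bound, since that
determinant can be smaller than the error. Lower bounds are available after adding
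random noise to the matrix; see Basak--Paquette--Zeitouni \cite{BPZ}.
\end{itemize}

Our aim is one formula that contains the rates in B, the dichotomy in C, and the
radii in D. To state it, put
\[
F_+(z)=\sum_{j\ge0}f_jz^j,\qquad F_-(z)=\sum_{j<0}f_jz^j
\]
Let $R_+\in[1,\infty]$ be the largest number such that $F_+$ continues
meromorphically to $\abs z<R_+$, and $R_-\in[0,1]$ the smallest such that $F_-$
continues meromorphically to $\abs z>R_-$. In $R_-<\abs z<R_+$, we write
$f(z)=F_+(z)+F_-(z)$.

Call $f$ \emph{continuable} if $R_-<R_+$. Because $f\in L^2$, neither of $F_\pm$ can
have a pole on $\partial\bbD$. So $f$ is continuable exactly when it is the $L^2$
boundary value of a function analytic in one of the annuli in C. For $\rho=1$ and
for $R_-<\rho<R_+$, let
\begin{equation}\label{1.3}
J_f(\rho)=\int\log\abs{f(\rho e^{i\theta})}\,\frac{d\theta}{2\pi}
+\sum_p\Bigl|\log\frac{\abs p}{\rho}\Bigr|,\qquad \calE(f)=\inf_\rho J_f(\rho)
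\end{equation}
The sum is over the poles of $f$ between the circles $\abs z=1$ and $\abs z=\rho$,
with multiplicity. If $f$ is not continuable, then $\calE(f)=\log G(f)$. We will
prove that
\begin{equation}\label{1.4}
\limsup_{n\to\infty}\frac1n\log\abs{D_n(a-\lambda)}=\calE(a-\lambda)
\end{equation}
for a.e.\ $\lambda$ if $a$ is continuable, or has more than a quarter of a
derivative in $L^2$, or is piecewise continuous with essential range of zero area.
For all these symbols, \eqref{1.4} determines $\lim\nu_n$ when it exists, and a
noncanonical limit forces analytic continuation. We make no claim that the limit
exists. The precise statements are in Section~\ref{s4}.

Section~\ref{s2} treats shifts of the symbol by a fixed power of $z$, which is
enough for continuable symbols and for continuous symbols without zeros.
Section~\ref{s3} has two examples. For the remaining symbols there is no winding
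number, and the number of small singular values can grow with $n$. They are the
subject of Sections~\ref{s5} and~\ref{s6}.

Several ideas are borrowed. Lemma~\ref{L2.2} is a quantitative form of the argument
by which Hadamard \cite{Had} found radii of meromorphy from Hankel determinants. The
recursion for complex symbols is Baxter's \cite{Bax}, and summing it off the unit
circle is the method of \cite{NT} and \cite{Sim}. For banded matrices, the shifted
determinants we use were studied together by Duits--Kuijlaars \cite{DK}.

\section{The Annulus Result}\label{s2}

We use two classical forms of Szeg\H{o}'s theorem; see \cite[Ch.~2]{OPUC1} and
\cite[Ch.~5]{BS}.
\begin{itemize}
\item[(S1)] If $0\le w\in L^1$, then $D_n(w)\ge G(w)^n$ and $D_n(w)^{1/n}\to G(w)$.
\item[(S2)] If $g$ is continuous, has no zeros, and has winding number $0$, then
$\abs{D_n(g)}^{1/n}\to G(g)$.
\end{itemize}
Fix $f\in L^2$. For $n\ge0$ and $k\in\bbZ$, define
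\begin{equation}\label{2.1}
\tau_{n,k}=D_n(z^{-k}f)=\det(f_{i-j+k})_{0\le i,j<n},\qquad
l_k=\limsup_{n\to\infty}\abs{\tau_{n,k}}^{1/n}
\end{equation}
The number $D_n(fg)$ is the inner product of $\bigwedge_{i<n}\bar gz^i$ and
$\bigwedge_{j<n}fz^j$. The Schwarz inequality and (S1) therefore give
\begin{equation}\label{2.2}
\abs{D_n(fg)}^2\le D_n(\abs f^2)D_n(\abs g^2),\qquad l_k\le G(f)
\end{equation}
The Desnanot--Jacobi identity for $T_{n+1}(z^{-k}f)$ reads
\begin{equation}\label{2.3}
\tau_{n,k}^2-\tau_{n+1,k}\tau_{n-1,k}=\tau_{n,k+1}\tau_{n,k-1}\qquad(n\ge1)
\end{equation}

There are two symmetries. Replacing $f$ by $z^{-k}f$ shifts the second index of
$\tau$, preserves $R_\pm$, and subtracts $k\log\rho$ from $J_f(\rho)$. Replacing
$f(z)$ by $f(1/z)$, which we call \emph{reflection}, transposes $T_n$ and replaces
$k,R_\pm,\rho$ by $-k,1/R_\mp,1/\rho$.

The section is built on the following.

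\begin{theorem}\label{T2.1}
Suppose $l_{k-1}l_{k+1}<l_k^2$. Put $\rho_-=l_{k-1}/l_k$ and
$\rho_+=l_k/l_{k+1}\in(0,\infty]$. Then $R_-\le\rho_-<\rho_+\le R_+$, so $f$ is
continuable, and
\begin{equation}\label{2.4}
J_f(\rho)-k\log\rho\le\log l_k\qquad(\rho_-<\rho<\rho_+)
\end{equation}
\end{theorem}

\begin{lemma}\label{L2.2}
Let $0<\gamma\le1$ and $m\ge1$ obey $32e^{-\gamma m}\le\gamma^2$. Suppose that
\[
\abs{x_m}\ge\max(1,\abs{x_{m-1}}),\qquad
\abs{x_n^2-x_{n+1}x_{n-1}}\le e^{-\gamma n}\quad(n\ge m)
\]
Then $x_n\ne0$ for $n\ge m$, and $x_{n+1}/x_n$ converges to a limit of modulus at
least $e^{-\gamma/4}$.
\end{lemma}

\begin{proof}
The case $n=m$ shows that $x_{m-1}\ne0$. Put $r_n=x_{n+1}/x_n$, so
$\abs{r_{m-1}}\ge1$. Let $n\ge m$ and suppose $\abs{r_j}\ge e^{-\gamma/4}$ for
$m-1\le j<n$. For $m\le j\le n$, we then have $\abs{x_j}\ge e^{-\gamma(j-m)/4}$,
and hence
\[
r_j=r_{j-1}(1-\delta_j),\qquad
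\abs{\delta_j}\le e^{-\gamma j}\abs{x_j}^{-2}\le e^{-\gamma m}e^{-\gamma(j-m)/2}
\]
Thus $\sum\abs{\delta_j}\le4\gamma^{-1}e^{-\gamma m}\le\gamma/8$, and
$\abs{r_n}\ge1-\gamma/8\ge e^{-\gamma/4}$. By induction these bounds hold for all
$n$. Since the $\delta_j$ are summable, $r_n$ converges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2.1}]
We may take $k=0$. Choose $0<b<l_0$ and $b_\pm>l_{\pm1}$ so that
$b_+b_-=e^{-\gamma}b^2$ with $0<\gamma\le1$. The sequence $x_n=b^{-n}\tau_{n,0}$ is
unbounded, so $\abs{x_m}\ge\max(1,\abs{x_{m-1}})$ for infinitely many $m$. By
\eqref{2.3}, Lemma~\ref{L2.2} applies when such an $m$ is large. Hence
$\tau_{n,0}\ne0$ for $n\ge m$, and $h_n=\tau_{n+1,0}/\tau_{n,0}$ has a limit
$h\ne0$. Necessarily $\abs h=l_0$.

For $n\ge m$, the matrix $T_n(f)$ is invertible. So there are unique polynomials
$\Phi_n$, monic of degree $n$, and $\Psi_n$, of degree at most $n$ with
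$\Psi_n(0)=1$, such that
\begin{equation}\label{2.5}
(f\Phi_n)_j=0\quad(0\le j\le n-1),\qquad (f\Psi_n)_j=0\quad(1\le j\le n)
\end{equation}
Let $\beta_n=\Phi_n(0)$, and let $\eta_n$ be the coefficient of $z^n$ in $\Psi_n$.
By Cramer's rule,
\begin{equation}\label{2.6}
(f\Phi_n)_n=h_n,\qquad \beta_n=(-1)^n\frac{\tau_{n,-1}}{\tau_{n,0}},\qquad
\eta_n=(-1)^n\frac{\tau_{n,1}}{\tau_{n,0}}
\end{equation}
Therefore $\limsup\abs{\beta_n}^{1/n}=\rho_-$ and
$\limsup\abs{\eta_n}^{1/n}=1/\rho_+$. The polynomials $\Phi_{n+1}-z\Phi_n$ and
$(\Psi_{n+1}-\Psi_n)/z$ have degree at most $n$ and obey, respectively, the second
and the first condition in \eqref{2.5}. This gives the recursion
\begin{equation}\label{2.7}
\Phi_{n+1}=z\Phi_n+\beta_{n+1}\Psi_n,\qquad
\Psi_{n+1}=\Psi_n+\eta_{n+1}z\Phi_n
\end{equation}

Let $\wti\Phi_n$ and $\wti\Psi_n$ be the Taylor polynomials of order $n-1$ at $0$
of $F_+\Phi_n$ and $F_+\Psi_n$. Neither $F_-\Phi_n$ nor $F_-\Psi_n$ contains a power
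above $z^{n-1}$. So \eqref{2.5} and \eqref{2.6} imply that, as $z\to0$,
\begin{equation}\label{2.8}
F_+\Phi_n-\wti\Phi_n=h_nz^n+O(z^{n+1}),\qquad F_+\Psi_n-\wti\Psi_n=O(z^{n+1})
\end{equation}
and, as $z\to\infty$,
\begin{equation}\label{2.9}
F_-\Phi_n+\wti\Phi_n=O(z^{-1}),\qquad F_-\Psi_n+\wti\Psi_n=O(1)
\end{equation}
Multiply \eqref{2.7} by $F_+$ and keep the powers up to $z^n$. By \eqref{2.8}, this
shows that $(\wti\Phi_n,\wti\Psi_n)$ also solves \eqref{2.7}. Moreover,
\begin{equation}\label{2.10}
\wti\Psi_n\Phi_n-\wti\Phi_n\Psi_n=h_nz^n
\end{equation}
because the left side is a polynomial which is $h_nz^n+O(z^{n+1})$ at $0$, by
\eqref{2.8}, and $O(z^n)$ at infinity, by \eqref{2.9}.

Each step of \eqref{2.7} multiplies the column vector $(z^{-n}\Phi_n,\Psi_n)$ by
\[
\begin{pmatrix}1&\beta_{n+1}z^{-n-1}\\ \eta_{n+1}z^{n+1}&1\end{pmatrix}
\]
The off-diagonal entries are uniformly summable on every circle $\abs z=\rho$ with
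$\rho_-<\rho<\rho_+$, so both solutions converge uniformly there. By the maximum
principle, $\Psi_n$ and $\wti\Psi_n$ have analytic limits $\Psi$ and $\wti\Psi$ in
$\abs z<\rho_+$. Likewise, $z^{-n}\Phi_n$ and $z^{-n}\wti\Phi_n$ have analytic
limits $\Phi$ and $\wti\Phi$ in $\rho_-<\abs z\le\infty$. We have
$\Psi(0)=\Phi(\infty)=1$.

Comparing coefficients in \eqref{2.8} and \eqref{2.9} gives $F_+=\wti\Psi/\Psi$ near
$0$ and $F_-=-\wti\Phi/\Phi$ near infinity. Thus $R_+\ge\rho_+$ and
$R_-\le\rho_-$. By \eqref{2.10},
\[
f(z)=\frac{h}{\Psi(z)\Phi(z)}\qquad(\rho_-<\abs z<\rho_+)
\]
By Jensen's formula, the mean of $\log\abs f$ on $\abs z=\rho$ is
\[
\log\abs h-\sum_{\Psi(p)=0}\log^+\frac{\rho}{\abs p}
-\sum_{\Phi(p)=0}\log^+\frac{\abs p}{\rho}
\]
Counting multiplicity, the poles of $F_+$ are among the zeros of $\Psi$, and those
of $F_-$ are among the zeros of $\Phi$. This proves \eqref{2.4}.
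\end{proof}

The reverse of \eqref{2.4} always holds.

\begin{lemma}\label{L2.3}
For all $k$, $\log l_k\le\calE(z^{-k}f)$.
\end{lemma}

\begin{proof}
By the symmetries and \eqref{2.2}, it suffices to show $\log l_0\le J_f(\rho)$ for
$f\ne0$ and $1<\rho<R_+$. Since $J_f$ is continuous there, we may assume that no
pole lies on $\abs z=\rho$. Let $g(z)=f(\rho z)$ on $\partial\bbD$. By the residue
theorem,
\[
\rho^{i-j}f_{i-j}=g_{i-j}-\sum_{1<\abs p<\rho}\rho^{i-j}
\operatorname{Res}_p\bigl(f(z)z^{j-1}z^{-i}\bigr)
\]
The $n\times n$ matrix on the left has determinant $D_n(f)$. Expanding $z^{-i}$
about $p$, we see that a pole of order $d$ contributes $d$ matrices of rank at most
one, each of norm at most $Cn^d(\rho/\abs p)^n$. Call all these matrices
$E_1,\dots,E_M$, and their norm bounds $c_1,\dots,c_M$.

The polynomial $\det(T_n(g)+\sum t_rE_r)$ has degree at most one in each $t_r$. If
$\abs{t_r}\le\veps/(Mc_r)$ for all $r$, its modulus is at most
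$\prod_j(s_j+\veps)$, where the $s_j$ are the singular values of $T_n(g)$. By
Cauchy's estimates,
\[
\abs{D_n(f)}\le\prod_{r=1}^M\Bigl(1+\frac{Mc_r}{\veps}\Bigr)\prod_{j=1}^n(s_j+\veps)
\]
Now $(s+\veps)^2\le(1+\veps)(s^2+\veps)$ and $T_n(g)^*T_n(g)\le T_n(\abs g^2)$. So
the square of the last product is at most $(1+\veps)^nD_n(\abs g^2+\veps)$. Take
$n$th roots, use (S1), and let $\veps\downarrow0$.
\end{proof}

\begin{theorem}\label{T2.4}
Let $f\in L^2$.
\begin{itemize}
\item[(a)] If $f$ is continuable, then $\log l_k=\calE(z^{-k}f)$ for all $k$.
\item[(b)] If $f$ is not continuable, then $l_k=l_0$ for all $k$.
\end{itemize}
\end{theorem}

\begin{proof}
(a) Assume $f\ne0$. The sequence
$e_k=\calE(z^{-k}f)=\inf_\rho(J_f(\rho)-k\log\rho)$ is concave, with values in
$[-\infty,\infty)$, and $\log l_k\le e_k$. The series $\sum f_jz^j$ converges in
some open annulus. Choose a circle $\abs z=\rho$ in it on which $f$ has no zeros,
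and let $k_0$ be the winding number of $f$ on that circle. Since
$\det(\rho^{i-j+k}f_{i-j+k})=\rho^{nk}\tau_{n,k}$, (S2) gives
$\log l_{k_0}=J_f(\rho)-k_0\log\rho$. So $\log l_{k_0}=e_{k_0}>-\infty$.

Suppose $k\ge k_0$ and $\log l_k=e_k$, but $\log l_{k+1}<e_{k+1}$. Then $e_{k+1}$ is
finite. By concavity, so is $e_k$, and $\log l_{k-1}\le2e_k-e_{k+1}$. Hence
$l_{k-1}l_{k+1}<l_k^2$. By \eqref{2.4}, $e_{k+1}\le\log l_k-\log\rho$ for
$\rho_-<\rho<\rho_+$. Letting $\rho\uparrow\rho_+$ gives $e_{k+1}\le\log l_{k+1}$, a
contradiction. This proves (a) for $k\ge k_0$, and reflection gives $k\le k_0$.

(b) By Theorem~\ref{T2.1}, $l_k^2\le l_{k-1}l_{k+1}$ for all $k$. So either every
$l_k$ vanishes or $\log l_k$ is finite and convex on $\bbZ$. In the second case it
is bounded above, by \eqref{2.2}, and therefore constant.
\end{proof}

\section{Two Examples}\label{s3}

The first example connects Theorem~\ref{T2.4} with \cite{NT} and \cite{Sim}. The
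second shows what Theorem~\ref{T2.4} leaves undone.

\begin{example}[Continuous symbols; poles of $D(z)^{-1}$]\label{E3.1}
Let $f$ be continuous, with no zeros and winding number $0$. By Jensen's formula,
\[
J_f(\rho)=\log G(f)+\sum_\zeta\Bigl|\log\frac{\abs\zeta}{\rho}\Bigr|
\]
where the sum is over the zeros of $f$ between $\abs z=1$ and $\abs z=\rho$. Let
$r_1\le r_2\le\cdots$ be the moduli of the zeros in $1<\abs z<R_+$, followed by
$R_+,R_+,\dots$ if there are only finitely many. For $k\ge1$, the function
$J_f(\rho)-k\log\rho$ approaches its infimum at $\rho=r_k$. So
\begin{equation}\label{3.1}
\limsup_{n\to\infty}\abs{D_n(z^{-k}f)}^{1/n}=e^{\calE(z^{-k}f)}
=\frac{G(f)}{r_1r_2\cdots r_k}
\end{equation}
This follows from Theorem~\ref{T2.4}(a) if $f$ is continuable, and from
Theorem~\ref{T2.4}(b) and (S2) if it is not. Reflection gives the case $k\le-1$.

Now let $f$ be a positive continuous weight. Then
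$f(z)=D(z)\overline{D(1/\bar z)}$, so $R_+$ is the radius of meromorphy of
$D(z)^{-1}$, and the zeros above are its poles. By \eqref{2.6} and \eqref{2.3},
\[
\frac{\tau_{n,1}}{\tau_{n,0}}=(-1)^{n-1}\alpha_{n-1},\qquad
\frac{\tau_{n,2}}{\tau_{n,0}}
=\alpha_{n-1}^2-(1-\abs{\alpha_{n-1}}^2)\alpha_n\alpha_{n-2}
\]
Thus $k=1$ in \eqref{3.1} is the Nevai--Totik theorem for such weights. Larger $k$
recover from the $\alpha$'s the exact modulus of each further pole. For the
Rogers--Szeg\H{o} weight \cite[Example~3.1]{Sim}, $\alpha_n=(-1)^nR^{-n-1}$, so
$\tau_{n,2}/\tau_{n,0}=R^{-4n}$. This gives $r_1=R$ and $r_2=R^3$, in agreement
with the poles at $-R$ and $-R^3$.
\end{example}

\begin{example}[A singular inner factor]\label{E3.2}
Let $f=Ig$, where
\[
I(z)=\exp\Bigl(-\frac{1+z}{1-z}\Bigr),\qquad
g(z)=\exp\sum_{j\ge1}e^{-j^{3/4}}(-z)^{-j}
\]
Then $f^{\pm1}\in L^\infty$ and $G(f)=1$. If $R_-<1$, then $g=f/I$ would be analytic
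at $-1$, contrary to Pringsheim's theorem. If $R_+>1$, then $I=f/g$ would be
analytic at $1$. So $f$ is not continuable.

For $r<1$, put $I_r(z)=I(rz)$. The formula of Geronimo--Case and Borodin--Okounkov
\cite{GC,BO} says that
\[
D_n(I_rg)=I(0)^n\exp\Bigl(\sum_{j\ge1}j(\log I_r)_j(\log g)_{-j}\Bigr)
\det(\delta_{ij}-K_{ij})_{i,j\ge n}
\]
where $K_{ij}=\sum_{p\ge1}(g/I_r)_{i+p}(I_r/g)_{-j-p}$. Cauchy's estimates give
$\abs{(I_r)_j}\le1$ and $\abs{(1/I_r)_j}\le Ce^{3\sqrt j}$. Since the weight
$e^{j^{2/3}}$ is submultiplicative, $\abs{(g^{\pm1})_{-j}}\le Ce^{-j^{2/3}}$. Hence
$\abs{K_{ij}}\le Ce^{3\sqrt i-j^{2/3}/4}$. By Hadamard's inequality, the Fredholm
series is bounded uniformly in $n$ and $r$. Letting $r\uparrow1$, we get
$\abs{D_n(f)}\le Ce^{-n}$, so $l_0<G(f)$.
\end{example}

So for a discontinuous symbol, the common value in Theorem~\ref{T2.4}(b) need not
be $G(f)$, and \eqref{1.4} can fail at individual $\lambda$. We must show that such
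$\lambda$ are rare.

\section{Overview and Main Results}\label{s4}

We write $a\in H^s$ if $\sum\abs j^{2s}\abs{a_j}^2<\infty$. A function is
\emph{piecewise continuous} if it is a uniform limit of step functions; this allows
infinitely many jumps.

\begin{definition}
A symbol $a\in L^2$ is \emph{admissible} if at least one of the following holds:
\begin{itemize}
\item[(i)] $a\in H^s$ for some $s>\frac14$.
\item[(ii)] $a$ is piecewise continuous and its essential range has zero area.
\item[(iii)] $a$ is continuable.
\end{itemize}
\end{definition}

Class (i) contains all functions of bounded variation and all H\"older functions of
exponent above $\frac14$. In particular, it contains Brownian loops and closed
Peano curves. Our main result is:

\begin{theorem}\label{T4.1}
If $a$ is admissible, then for a.e.\ $\lambda\in\bbC$,
\begin{equation}\label{4.1}
\limsup_{n\to\infty}\frac1n\log\abs{D_n(a-\lambda)}=\calE(a-\lambda)
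\end{equation}
If $a$ is continuable, \eqref{4.1} holds for every $\lambda$. If $a$ is any
piecewise continuous function, it holds for every $\lambda$ outside the essential
range.
\end{theorem}

\begin{theorem}\label{T4.2}
Let $a$ be admissible and suppose $\nu_n\to\nu$ weakly. Then, in the sense of
distributions,
\begin{equation}\label{4.2}
\nu=\frac1{2\pi}\,\Delta_\lambda\,\calE(a-\lambda)
\end{equation}
In particular, either $\nu=\nu_\can$, or $a$ continues analytically to an annulus
$r<\abs z<1$ or $1<\abs z<R$.
\end{theorem}

For continuous symbols, the dichotomy can be made an equivalence.

\begin{theorem}\label{T4.3}
Let $a$ be continuous with range of zero area, and suppose $\nu_n\to\nu$. Then
$\nu\ne\nu_\can$ if and only if one of the following holds:
\begin{itemize}
\item[(1)] $R_-<1$, and $a$ has positive winding number about some point.
\item[(2)] $R_+>1$, and $a$ has negative winding number about some point.
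\end{itemize}
\end{theorem}

Without any assumption of convergence, we have:

\begin{theorem}\label{T4.4}
Let $a$ be admissible and not continuable. Every weak limit point $\nu$ of
$\{\nu_n\}$ obeys $U^\nu\le U^{\nu_\can}$, and for a.e.\ $\lambda$ some limit point
gives equality at $\lambda$. For each component $\Omega$ of the complement of the
essential range, some limit point obeys $U^\nu=U^{\nu_\can}$ on $\Omega$, and so
$\nu(\Omega)=0$.
\end{theorem}

Theorem~\ref{T2.4}(a) already gives \eqref{4.1} for continuable symbols. For the
others, we first discard a few singular values, which makes a lower bound easy. We
then show that, in the absence of continuation, putting them back does not change
the rate. Let $\Pi_{N,k}(f)$ be the product of the $N-k$ largest singular values of
$T_N(f)$.

\begin{definition}
A function $f\in L^2$ is \emph{tame} if, along some sequence $N\to\infty$, there
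are integers $k=k(N)\ge0$ with
\begin{equation}\label{4.3}
k^2\log N=o(N),\qquad \Pi_{N,k}(f)\ge e^{-o(N)}G(f)^N
\end{equation}
\end{definition}

\begin{theorem}\label{T4.5}
If $f\in L^2$ is tame and not continuable, then
$\limsup\abs{D_n(f)}^{1/n}=G(f)$.
\end{theorem}

\begin{theorem}\label{T4.6}
{\rm(a)} If $a\in H^s$ with $s>\frac14$, then $a-\lambda$ is tame for a.e.\
$\lambda$.

{\rm(b)} Every piecewise continuous $f$ with $1/f\in L^\infty$ is tame.
\end{theorem}

To pass from determinants to eigenvalues, we need a standard fact.

\begin{proposition}\label{P4.7}
For $a\in L^2$, the family $\{\nu_n\}$ is tight. If $\nu_n\to\nu$ along a
subsequence, then along it $\limsup U^{\nu_n}\le U^\nu$ everywhere, with equality
a.e.
\end{proposition}

\begin{proof}
By Schur's inequality,
$\int\abs w^2d\nu_n\le n^{-1}\norm{T_n(a)}_\HS^2\le\norm a_2^2$. This gives
tightness, and also convergence of the integrals of continuous functions of
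logarithmic growth. Using $\max(\log\abs{w-\lambda},-M)$ and letting $M\to\infty$,
we get the inequality. Using $w\mapsto\int_B\log\abs{w-\lambda}\,d^2\lambda$ for a
disk $B$, we get $\int_BU^{\nu_n}\to\int_BU^\nu$. The $U^{\nu_n}$ are uniformly
bounded above on $B$, so Fatou's lemma gives
$\int_B\limsup U^{\nu_n}\ge\int_BU^\nu$.
\end{proof}

\begin{proof}[Deduction of Theorems~\ref{T4.1}--\ref{T4.4} from
Theorems~\ref{T4.5} and \ref{T4.6}]
The radii $R_\pm$ are the same for $a$ and $a-\lambda$. So Theorem~\ref{T4.1} follows
from Theorem~\ref{T2.4}(a) if $a$ is continuable, and from Theorems~\ref{T4.5} and
\ref{T4.6} if it is not.

If $\nu_n\to\nu$, then \eqref{1.2}, \eqref{4.1}, and Proposition~\ref{P4.7} give
$U^\nu(\lambda)=\calE(a-\lambda)$ a.e. This implies \eqref{4.2}. When $a$ is not
continuable, $\calE(a-\lambda)=U^{\nu_\can}(\lambda)$, so $\nu=\nu_\can$. This
proves Theorem~\ref{T4.2}.

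In Theorem~\ref{T4.3}, $\nu\ne\nu_\can$ exactly when
$\calE(a-\lambda)<\log G(a-\lambda)$ on a set of positive area. Let $\lambda$ be
outside the range. By Example~\ref{E3.1} and its reflection, the strict inequality
holds exactly when the winding number about $\lambda$ is negative and $R_+>1$, or is
positive and $R_-<1$. The winding number is locally constant, so the theorem
follows.

In Theorem~\ref{T4.4}, \eqref{2.2} and Proposition~\ref{P4.7} give
$U^\nu\le U^{\nu_\can}$ a.e. Both sides are subharmonic, so this holds everywhere.
If \eqref{4.1} holds at $\lambda$, choose a subsequence which realizes the $\limsup$
and along which $\nu_n$ has a limit $\nu$. By Proposition~\ref{P4.7},
$U^\nu(\lambda)\ge U^{\nu_\can}(\lambda)$. If we take $\lambda\in\Omega$, then
$U^\nu-U^{\nu_\can}$ is subharmonic in $\Omega$ and attains its maximum, $0$, at
$\lambda$. So it vanishes on $\Omega$.
\end{proof}

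\begin{remarks}
1. By Lindel\"of's theorem, the boundary values of a bounded analytic function
cannot have a jump. So a bounded symbol with a jump is never continuable. If it is
admissible, $\nu_\can$ is the only possible limit.

2. If Widom's conjecture is read as also asserting that $\nu_n$ converges, that
assertion is not proved here. The subsequence in Theorem~\ref{T4.4} may depend on
$\Omega$.

3. We do not know whether Theorem~\ref{T4.1} holds for every $a\in L^2$. The
exponent $\frac14$ is where the $N^{1-2s}$ of Section~\ref{s6} meets the $\sqrt N$
of Section~\ref{s5}.
\end{remarks}

It remains to prove Theorem~\ref{T4.5}, which we do in Section~\ref{s5}, and
Theorem~\ref{T4.6}, which we do in Section~\ref{s6}.

\section{The $\sqrt{n/\log n}$ Result}\label{s5}

The proof of Theorem~\ref{T4.5} has three steps:
\begin{itemize}
\item[(i)] Extend Theorem~\ref{T2.4}(b) to shifts $k$ that grow with $n$.
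\item[(ii)] Bound $\Pi_{N,k}(f)$ by a Toeplitz determinant of $fq$, where $q$ is a
polynomial of degree $2k$.
\item[(iii)] Trade the factor $q$ for a shift, by convexity in the degree of $q$.
\end{itemize}

\begin{theorem}\label{T5.1}
Suppose $f\in L^2$ is not continuable. Along any sequence of pairs $(N,K)$ with
$N\to\infty$ and $K^2\log N=o(N)$,
\[
\limsup\abs{\tau_{N,K}}^{1/N}\le l_0
\]
\end{theorem}

\begin{proof}
Normalize so that $\norm f_2=1$. By Hadamard's inequality, $\abs{\tau_{n,k}}\le1$
for all $n,k$. If the theorem fails, there are $b<0$ and $0<\delta\le1$ such that
$l_0<e^b$ and, along a subsequence,
\[
\abs{\tau_{N,K}}\ge e^{(b+2\delta)N}
\]
Then $K\ne0$ for large $N$. Passing to a further subsequence and reflecting if
necessary, we may assume $K\ge1$. Fix such a pair. For $n,k\ge0$, define
\[
\phi(k)=b+\delta\sqrt{k/K},\qquad y_{n,k}=\tau_{n,k}\,e^{-n\phi(k)}
\]

We have $\abs{y_{N,K}}\ge e^{\delta N}$. If $k\ge(b/\delta)^2K$, then $\phi(k)\ge0$,
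so $\abs{y_{n,k}}\le1$. For each fixed $k$, $y_{n,k}\to0$ as $n\to\infty$, because
$l_k=l_0<e^b$ by Theorem~\ref{T2.4}(b). Hence $\abs y$ attains its maximum
$A\ge e^{\delta N}$ at a point $(m,k)$ with $k<(b/\delta)^2K$.

Since $A\le e^{\abs bm}$, we have $m\ge\delta N/\abs b$. Since
$\sup_n\abs{y_{n,0}}$ is finite and independent of $(N,K)$, we have $k\ge1$ once $N$
is large. Put
\[
\gamma=2\phi(k)-\phi(k+1)-\phi(k-1)
\]
Then $\frac\delta4K^{-1/2}(k+1)^{-3/2}\le\gamma\le1$, so $\gamma\ge cK^{-2}$ with
$c>0$ depending only on $b$ and $\delta$. Therefore $\gamma m/\log N\to\infty$ and,
for large $N$, $\gamma\ge c/N$. So $32e^{-\gamma m}\le\gamma^2$ for large $N$.

Let $x_n=y_{n,k}/A$. Then $\abs{x_m}=1\ge\abs{x_{m-1}}$ and, by \eqref{2.3},
\[
\abs{x_n^2-x_{n+1}x_{n-1}}=A^{-2}\abs{y_{n,k+1}y_{n,k-1}}\,e^{-\gamma n}
\le e^{-\gamma n}
\]
Lemma~\ref{L2.2} now gives
\[
\log l_k\ge\phi(k)-\tfrac\gamma4\ge\tfrac12\bigl(\phi(k+1)+\phi(k-1)\bigr)\ge b
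\]
This contradicts $l_k=l_0<e^b$.
\end{proof}

Let $\calQ_m$ be the set of monic polynomials of degree $m$ with all zeros on
$\partial\bbD$. Fix $N$. For a polynomial $q$ and $n\ge0$, let
\begin{equation}\label{5.1}
H_n(q)=\det\Bigl(\int z^{i+j}\,q(z)f(z)z^{1-N}\,
\frac{d\theta}{2\pi}\Bigr)_{0\le i,j<n}
\end{equation}
where $z=e^{i\theta}$ and $H_0=1$. Reversing the order of the rows shows that
\begin{equation}\label{5.2}
\abs{H_n(q)}=\abs{D_n(z^{n-N}qf)},\qquad \abs{H_n(1)}=\abs{\tau_{n,N-n}}
\end{equation}

\begin{lemma}\label{L5.2}
{\rm(a)} If $u=z-\zeta$ divides $q$ and $n\ge1$, then
\begin{equation}\label{5.3}
H_n(q)^2=H_n(q/u)H_n(qu)-H_{n+1}(q/u)H_{n-1}(qu)
\end{equation}

{\rm(b)} If $q\in\calQ_m$, then $\abs{H_n(q)}^2\le(n+1)^{m^2}D_n(\abs f^2)$.

{\rm(c)} For $0\le k<N$, there is $q\in\calQ_{2k}$ with
$\abs{H_{N-k}(q)}\ge N^{-k}\Pi_{N,k}(f)$.
\end{lemma}

\begin{proof}
(a) The change of basis from $\{z^i\}$ to $\{u^i\}$ has determinant one, so we may
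replace $z^{i+j}$ by $u^{i+j}$ in \eqref{5.1}. Then \eqref{5.3} is the
Desnanot--Jacobi identity for the matrix defining $H_{n+1}(q/u)$.

(b) By \eqref{2.2} and \eqref{5.2}, it suffices to bound $D_n(\abs q^2)$ for
$m\ge1$. Heine's formula writes $D_n(w)$ as the integral of $\prod_{j=1}^nw(z_j)$
against a rotation invariant probability measure on $(\partial\bbD)^n$. Apply
H\"older's inequality to the $m$ linear factors of $q$. With the known value of
$D_n(\abs{1-z}^{2m})$ (see \cite{KS}), this gives
\[
D_n(\abs q^2)\le D_n(\abs{1-z}^{2m})
=\prod_{j=1}^n\frac{(j-1)!\,(j+2m-1)!}{(j+m-1)!^2}
\]
The $j$th factor is $\prod_{i=0}^{m-1}(1+\frac m{j+i})\le(1+\frac1j)^{m^2}$. So the
product is at most $(n+1)^{m^2}$.

(c) View $T_N(f)$ as the compression of multiplication by $f$ to the polynomials of
degree less than $N$. As $\omega$ runs over the $N$th roots of unity, the
polynomials $v_\omega=N^{-1/2}\sum_{j<N}\bar\omega^jz^j$ form an orthonormal basis,
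and $\langle v_\omega,P\rangle=N^{-1/2}P(\omega)$. For a set $X$ of $k$ roots of
unity, put
\[
v_X=\bigwedge_{\omega\notin X}v_\omega,\qquad q_X=\prod_{\omega\in X}(z-\omega)
\]
The exterior power $\bigwedge^{N-k}T_N(f)$ has norm $\Pi_{N,k}(f)$ and acts on a
space of dimension at most $N^k$. So for some $X$ and $Y$,
\begin{equation}\label{5.4}
\bigl|\bigl\langle v_Y,\bigl(\textstyle\bigwedge^{N-k}T_N(f)\bigr)v_X
\bigr\rangle\bigr|\ge N^{-k}\Pi_{N,k}(f)
\end{equation}
The polynomials $z^jq_X$, $0\le j<N-k$, span the same space as
$\{v_\omega\}_{\omega\notin X}$. Hence their wedge product is $c_Xv_X$, where
$\abs{c_X}^2=D_{N-k}(\abs{q_X}^2)\ge1$ by (S1). The left side of \eqref{5.4} is
therefore at most $\abs{D_{N-k}(fq_X\overline{q_Y})}$. On the circle,
$\overline{q_Y}$ is a unimodular constant times $z^{-k}q_Y$. By \eqref{5.2}, we can
take $q=q_Xq_Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4.5}]
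By \eqref{2.2}, we may assume $G(f)>0$. Normalize so that $G(f)=1$; we must show
$l_0\ge1$. Let $N$ be large and let $k=k(N)$ be as in \eqref{4.3}.

We first claim that, uniformly in $n\ge0$, $m\le4k$, and $q\in\calQ_m$,
\begin{equation}\label{5.5}
\abs{H_n(q)}\le e^{o(N)}N^{(n-N)^2/2}
\end{equation}
Let $0<\veps\le1$ and $d=\abs{n-N}$. By (S1),
$D_n(\abs f^2)^{1/2}\le C_\veps e^{\veps(N+d)}$. Since $n+1\le(N+1)e^{d/(N+1)}$ and
$k^2\log N=o(N)$, we also have $(n+1)^{8k^2}\le e^{\veps(N+d)}$ for large $N$.
Finally, $e^{2d}\le N^{d^2/2}$ if $N\ge e^4$. By Lemma~\ref{L5.2}(b),
$\abs{H_n(q)}\le C_\veps e^{2\veps N}N^{d^2/2}$, which proves \eqref{5.5}.

For $0\le m\le4k$, define
\[
M_m=\max\bigl\{N^{-(n-N)^2}\abs{H_n(q)}\bigm|n\ge0,\ q\in\calQ_m\bigr\}
\]
This is positive because $H_0=1$. It is attained because of \eqref{5.5} and the
compactness of $\calQ_m$. By \eqref{5.5}, Lemma~\ref{L5.2}(c), and \eqref{4.3},
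\begin{equation}\label{5.6}
M_{4k}\le e^{o(N)},\qquad M_{2k}\ge N^{-k-k^2}\Pi_{N,k}(f)\ge e^{-o(N)}
\end{equation}

Let $0<m<4k$, let $(n,q)$ attain $M_m$, and let $u$ be a monic linear factor of $q$.
Then $q/u\in\calQ_{m-1}$ and $qu\in\calQ_{m+1}$. If $n\ge1$, \eqref{5.3} gives
\[
M_m^2\le(1+N^2)M_{m-1}M_{m+1}\le N^4M_{m-1}M_{m+1}
\]
If $n=0$, the same bound holds, because then $M_{m\pm1}\ge N^{-N^2}=M_m$. Thus
$\log M_m+2m^2\log N$ is convex in $m$. Comparing $m=0,2k,4k$ and using \eqref{5.6},
\[
M_0\ge N^{-16k^2}M_{2k}^2/M_{4k}\ge e^{-o(N)}
\]

Let $n$ attain $M_0$. By \eqref{5.2} and \eqref{5.5},
\[
e^{-o(N)}\le N^{-(n-N)^2}\abs{\tau_{n,N-n}}\le e^{o(N)}N^{-(n-N)^2/2}
\]
Hence $(n-N)^2\log N=o(N)$ and $\abs{\tau_{n,N-n}}\ge e^{-o(N)}$. In particular,
$n/N\to1$. Theorem~\ref{T5.1}, applied to the pairs $(n,N-n)$, gives $l_0\ge1$.
\end{proof}

\section{The $H^s$ Result}\label{s6}

We now prove Theorem~\ref{T4.6}. Let $P$ be the orthogonal projection of $L^2$ onto
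the polynomials of degree less than $N$. For $f\in L^2$ and such a polynomial $x$,
put $K_fx=(1-P)(fx)$. With $T=T_N(f)$,
\begin{equation}\label{6.1}
T^*T+K_f^*K_f=T_N(\abs f^2),\qquad
\norm{K_f}_\HS^2=\sum_j\min(\abs j,N)\abs{f_j}^2
\end{equation}
Define
\begin{equation}\label{6.2}
W=T_N(\abs f^2+N^{-1}),\qquad Y=W^{-1/2}(K_f^*K_f+N^{-1})W^{-1/2}
\end{equation}
and let $k$ be the number of eigenvalues of $Y$ larger than $\frac12$.

\begin{lemma}\label{L6.1}
If $\tr Y=o(N)$ and $k^2\log N=o(N)$ along some sequence $N\to\infty$, then $f$ is
tame.
\end{lemma}

\begin{proof}
By \eqref{6.1}, $T^*T=W^{1/2}(1-Y)W^{1/2}$, and so $0\le Y\le1$. Take exterior
powers of order $N-k$. Since $1-y\ge e^{-2y}$ on $[0,\frac12]$, the norm of
$\bigwedge^{N-k}(1-Y)$ is at least $e^{-2\tr Y}$. The smallest eigenvalue of
$\bigwedge^{N-k}W$ is at least $\norm W^{-k}\det W$. By (S1),
$\det W\ge G(f)^{2N}$, and clearly $\norm W\le\tr W=N\norm f_2^2+1$. Thus
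\[
\Pi_{N,k}(f)^2\ge e^{-2\tr Y}(N\norm f_2^2+1)^{-k}G(f)^{2N}
\]
which gives \eqref{4.3}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4.6}]
(a) We may assume $\frac14<s\le\frac12$. Let $f=a-\lambda$. Then $K_f=K_a$ does not
depend on $\lambda$, and $\norm{K_a}_\HS^2=O(N^{1-2s})$ by \eqref{6.1}.

Put $w_\lambda=\abs{a-\lambda}^2+N^{-1}$, so that $W=T_N(w_\lambda)$. If
$y=W^{-1}x$, the Schwarz inequality gives
\[
\langle x,y\rangle^2\le\int\frac{\abs x^2}{w_\lambda}\frac{d\theta}{2\pi}
\int\abs y^2w_\lambda\frac{d\theta}{2\pi}
=\langle x,T_N(1/w_\lambda)x\rangle\,\langle x,y\rangle
\]
That is, $W^{-1}\le T_N(1/w_\lambda)$. At each point of the circle,
\[
\int_{\abs\lambda<R}\frac{d^2\lambda}{w_\lambda}
\le\int_{\abs\lambda<R}\frac{d^2\lambda}{\abs\lambda^2+N^{-1}}=\pi\log(1+NR^2)
\]
Since $\tr Y=\tr\bigl((K_a^*K_a+N^{-1})W^{-1}\bigr)$, it follows that
\[
\int_{\abs\lambda<R}\tr Y\,d^2\lambda
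\le\pi\log(1+NR^2)\bigl(\norm{K_a}_\HS^2+1\bigr)=O(N^{1-2s}\log N)
\]
Choose $\sigma$ with $1-2s<\sigma<\frac12$. By Fatou's lemma,
$\liminf N^{-\sigma}\tr Y=0$ for a.e.\ $\lambda$. Since $k\le2\tr Y$,
Lemma~\ref{L6.1} applies to each such $\lambda$.

(b) Let $\abs f\ge\delta>0$ a.e., so that $W\ge\delta^2$. By \eqref{6.1} and
dominated convergence,
\[
\tr Y\le\delta^{-2}\bigl(\norm{K_f}_\HS^2+1\bigr)=o(N)
\]
Choose a step function $g$ with $\norm{f-g}_\infty\le\delta/4$. Since
$g_j=O(1/\abs j)$, we have $\norm{K_g}_\HS^2=O(\log N)$. So
$\norm{K_gx}\le\frac\delta4\norm x$ on a subspace of codimension $O(\log N)$. On
that subspace, for $N\ge4/\delta^2$,
\[
\norm{K_fx}^2+N^{-1}\norm x^2\le\tfrac12\delta^2\norm x^2
\le\tfrac12\langle x,Wx\rangle
\]
By the min-max principle, $k=O(\log N)$, and Lemma~\ref{L6.1} applies.
\end{proof}

\end{document}
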